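\documentclass[11pt,a4paper]{article}

\usepackage{amsmath,amsfonts,amssymb,amsthm}
\usepackage{hyperref}

\theoremstyle{plain}
\newtheorem{theo}{Theorem}[section]
\newtheorem{prop}[theo]{Proposition}
\newtheorem{lemm}[theo]{Lemma}
\newtheorem{coro}[theo]{Corollary}
\newtheorem{defi}[theo]{Definition}
\theoremstyle{definition}
\newtheorem{nota}[theo]{Notation}
\newtheorem{rema}[theo]{Remark}
\DeclareMathOperator{\dive}{div}
\DeclareMathOperator{\diag}{diag}

\def\eps{\varepsilon}
\def\xR{\mathbf{R}}
\def\xT{\mathbf{T}}
\def\xZ{\mathbf{Z}}
\def\jb#1{\langle #1\rangle}
\def\nm#1{\lVert #1\rVert}
\def\cA{\mathcal{A}}
\def\cC{\mathcal{C}}
\def\cD{\mathcal{D}}
\def\cE{\mathcal{E}}
\def\cH{\mathcal{H}}
\def\cJ{\mathcal{J}}
\def\cK{\mathcal{K}}
\def\cP{\mathcal{P}}
\def\cR{\mathcal{R}}
\def\sH{\mathsf{H}}
\def\sE{\mathsf{E}}
\def\fa{\mathfrak{a}}
\def\fj{\mathfrak{j}}
\def\fm{\mathfrak{m}}
\def\fn{\mathfrak{n}}
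\def\Ua{U_{\mathrm{ap}}}

\numberwithin{equation}{section}

\begin{document}

\title{Three-dimensional standing gravity waves\\ in a deep rectangular basin}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove the existence of three-dimensional, time-periodic standing waves on infinitely deep water, under gravity and without surface tension. In two dimensions this is a theorem of Iooss, Plotnikov and Toland. The problem is quasi-linear, it has infinitely many exact resonances as well as small divisors, and it contains no physical parameter by which these could be removed. We show that every three-dimensional normal mode of every rectangular basin, the square included, gives rise to $C^\infty$ standing waves. The amplitudes smaller than $r$ which have to be excluded form a set of measure $O(r^n)$ for every $n$. The proof shows that, in suitable variables, the linearized operator is a monotone function of the amplitude. The nonlinear equation is then paralinearized and solved by the contraction principle.
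\end{abstract}

\tableofcontents

\section{Introduction}

Can the water in a deep rectangular basin oscillate periodically in time, with a surface that depends on both horizontal variables? Linear theory provides infinitely many such motions, the normal modes of the basin. We prove that each of them persists for the full water wave equations.

After the scaling described in \S\ref{s:equations}, we have to find solutions, $2\pi$-periodic in $t$ and doubly periodic in $x\in\xR^2$, of the system
\begin{equation}\label{WW}
\left\{
\begin{aligned}
&\partial_t\eta=G(\eta)\psi,\\
&\partial_t\psi=-\mu\eta-\frac12|\nabla\psi|^2
+\frac12\frac{\bigl(G(\eta)\psi+\nabla\eta\cdot\nabla\psi\bigr)^2}{1+|\nabla\eta|^2}.
\end{aligned}
\right.
\end{equation}
Here $\eta$ is the elevation of the surface, $\psi$ is the trace of the velocity potential, $G(\eta)$ is the Dirichlet to Neumann operator, and $\mu$ is proportional to the square of the physical period. The normal mode under consideration corresponds to $\mu=1$ and is
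\begin{equation}\label{U1}
U_1=\bigl(c(x)\cos t,\,-c(x)\sin t\bigr),\qquad c(x)=\cos(ax_1)\cos(bx_2),
\end{equation}
where $a,b>0$ and $a^2+b^2=1$.

Two-dimensional standing waves are well understood. In deep water, the first terms of their expansion in powers of the amplitude are in Rayleigh~\cite{Ray}, and Amick and Toland~\cite{AT} proved that the expansion can be continued to all orders. Existence was established with the Nash--Moser method, by Plotnikov and Toland~\cite{PT} in finite depth and by Iooss, Plotnikov and Toland~\cite{IPT} in infinite depth. Later work has produced multimodal waves~\cite{IPmulti}, waves with surface tension~\cite{AB}, and quasi-periodic standing waves~\cite{BM,BBHM}; see the survey~\cite{Berti}.

Three-dimensional standing waves have been studied by formal expansions since Verma and Keller~\cite{VK}, and numerically by Bryant and Stiassnie~\cite{BS} and Rycroft and Wilkening~\cite{RW}, among others. To our knowledge, the literature contains no proof that they exist. The small divisor problems that have been solved for three-dimensional gravity waves concern travelling waves. Iooss and Plotnikov~\cite{IP} constructed steady doubly periodic waves. Feola, Montalto and Terracina~\cite{FMT} constructed quasi-periodic travelling waves for most finite depths. Their proof uses the depth as a parameter and relies on the conservation of momentum. It requires a non-resonant lattice, which cannot be rectangular, and wave vectors of distinct lengths, whereas \eqref{U1} consists of four travelling waves of the same wavelength.

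The difficulties can be read off the linearization of \eqref{WW} at rest. On the Fourier mode $e^{i(lt+\xi\cdot x)}$ its determinant is
\[
|\xi|-l^2 .
\]
This vanishes for $\xi=l^2(a,b)$, for every $l$, so the bifurcation equation has infinitely many unknowns. In two dimensions the nonzero values of the determinant are integers. In three dimensions they can be arbitrarily small, at a rate that depends on the arithmetic of $a/b$, and there may be further exact resonances. Moreover, there is no conformal mapping to make the principal symbol of $G(\eta)$ constant.

Our result, Theorem~\ref{t:main}, is that for \emph{every} $(a,b)$, System~\eqref{WW} has smooth solutions
\[
(\eta,\psi)=\eps U_1+O(\eps^2),\qquad \mu=1+\kappa\eps^2,
\]
with an explicit $\kappa>0$, for all small $\eps$ outside a set whose density vanishes to infinite order at the origin.

The main new fact is a sign. Measured against the frequency of the standing wave, the frequency of every resonant harmonic and of every short wave increases with the amplitude (Propositions~\ref{p:hessian} and~\ref{p:symbol}). We deduce that the linearized operator is congruent to an increasing function of $\eps$. The small divisors can then be controlled without any asymptotic description of the spectrum, and without any diophantine condition at $\eps=0$.

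The other ingredients have precedents. The variation of eigenvalues of Galerkin truncations is used as in Berti and Bolle~\cite{BB}. The treatment of the transport term and the averaging in time follow \cite{BBHM,BGMR}. We compensate for the loss of derivatives by the smoothness of the remainder in Bony's paralinearization~\cite{Bony}. Alazard and M\'etivier~\cite{AM} proved the smoothness of the waves of \cite{IP} in this way, and our regularity argument is of the same kind. For the use of paradifferential operators in place of the Nash--Moser scheme we refer to H\"ormander~\cite{Hor}, Delort~\cite{Delort}, and Alazard and Shao~\cite{AS1,AS2}, whose fixed point formulation is the closest to ours.

\section{Main results}

\subsection{The equations}\label{s:equations}

Consider an incompressible, irrotational, inviscid fluid in an infinitely deep basin with vertical walls and cross-section $(0,L_1)\times(0,L_2)$. Its three-dimensional normal modes have wave vectors $k_0=(\pi m_1/L_1,\pi m_2/L_2)$, with integers $m_1,m_2\ge1$, and frequencies $\sqrt{g|k_0|}$. Fix one of them and set $(a,b)=k_0/|k_0|$. To look for a motion of frequency $\omega$, we measure lengths in units of $1/|k_0|$ and time in units of $1/\omega$. In the formulation of Zakharov and Craig--Sulem \cite{Zak,CS}, this gives \eqref{WW} with $\mu=g|k_0|/\omega^2$ and
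\[
G(\eta)\psi=(\partial_y\phi-\nabla\eta\cdot\nabla\phi)\big|_{y=\eta},
\]
where $\phi$ is the bounded harmonic function in $\{y<\eta(x)\}$ with trace $\psi$. We work on
\[
\xT\times\xT^2,\qquad \xT=\xR/2\pi\xZ,\qquad
\xT^2=\bigl(\xR/\tfrac{2\pi}{a}\xZ\bigr)\times\bigl(\xR/\tfrac{2\pi}{b}\xZ\bigr).
\]
If $\eta$ and $\psi$ are even in $x_1$ and in $x_2$, then the velocity is tangent to the walls of the basin.

\begin{defi}\label{d:sym}
Consider a real pair $Z=(Z_1,Z_2)$ of functions on $\xT\times\xT^2$ which is invariant under the four substitutions
\begin{equation}\label{subst}
\begin{gathered}
x_1\mapsto -x_1,\qquad x_2\mapsto -x_2,\\
(t,x_1)\mapsto(t+\pi,x_1+\pi/a),\qquad (t,x_2)\mapsto(t+\pi,x_2+\pi/b).
\end{gathered}
\end{equation}
We call $Z$ symmetric if $Z_1$ is even and $Z_2$ is odd in $t$, and antisymmetric if $Z_1$ is odd and $Z_2$ is even in $t$. The corresponding subspaces of a function space carry the subscripts $+$ and $-$.
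\end{defi}

The Fourier modes $(l,\xi)$ of such a pair satisfy
\begin{equation}\label{parity}
\xi=(aj_1,bj_2),\qquad j_1\equiv j_2\equiv l\pmod 2 .
\end{equation}
With $U=(\eta,\psi)$ we write \eqref{WW} as
\[
F(U):=\partial_tU-X(U)=0,
\]
leaving the dependence on $\mu$ implicit. The map $F$ sends symmetric pairs to antisymmetric pairs.

\begin{nota}
The dual lattice is $\Gamma=a\xZ\times b\xZ$, and $K=\{(\pm a,\pm b)\}$, so that $c=\frac14\sum_{k\in K}e^{ik\cdot x}$. For $\xi\in\Gamma$ we set $\jb{\xi}=|\xi|$ if $\xi\ne0$, and $\jb{0}=1$. The symbols $\int$ and $\iint$ denote \emph{mean values} over $\xT^2$ and $\xT\times\xT^2$, and $(\cdot,\cdot)$ is the scalar product associated with $\iint$. A bar over a real function, or over an operator, denotes its mean value in $t$. Constants may depend on $a$ and $b$.
\end{nota}

\subsection{Existence of three-dimensional standing waves}

Set
\begin{equation}\label{kappa}
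\Theta(q)=1-q+\frac{3q^4}{16}-\frac{q^2(q-1)^2}{4-q},\qquad
\kappa=\frac{2+\Theta(2a)+\Theta(2b)}{16}.
\end{equation}
We shall see that $\kappa\ge5/36$.

\begin{theo}\label{t:main}
Let $a,b>0$ with $a^2+b^2=1$, and let $U_1$ be given by \eqref{U1}. There exist symmetric trigonometric polynomials $U_2,U_3,\dots$ and a Borel set $\cE\subset(0,1)$ with the following properties.

i) For every $n$, the measure of $(0,r)\setminus\cE$ is $O(r^n)$ as $r\to0$.

ii) For every $\eps\in\cE$, System~\eqref{WW} with $\mu=1+\kappa\eps^2$ has a symmetric solution $U^\eps\in C^\infty(\xT\times\xT^2)$.

iii) For all $m$ and $n$, as $\eps\to0$ in $\cE$,
\[
\Bigl\lVert U^\eps-\sum_{j=1}^n\eps^jU_j\Bigr\rVert_{C^m}=O(\eps^{n+1}).
\]
\end{theo}

\begin{rema}
i) In physical terms, standing waves exist for a set of frequencies $\omega$ which has full density at $\sqrt{g|k_0|}$ from below. They depend on both horizontal variables because $U_1$ does.

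ii) We make no assertion about the amplitudes outside $\cE$, nor about stability.
\end{rema}

The proof is arranged as follows. In Section~\ref{s:bif} we construct the $U_j$. In Section~\ref{s:lin} we put the linearized equation in Lagrangian form. In Section~\ref{s:small} we prove the monotonicity property, and deduce that a small divisor condition holds for most $\eps$. In Section~\ref{s:inv} we invert the linearized operator, in one pair of Sobolev spaces, under this condition. The nonlinear equation is solved in Section~\ref{s:para}.

\subsection{An example}

For the fundamental three-dimensional mode of a square basin, $a=b=1/\sqrt2$ and
\[
\kappa=\frac{45-8\sqrt2}{224}=0.1503\ldots
\]
The resonant modes are the solutions of $j_1^2+j_2^2=2l^4$. Besides the harmonics $j_1=j_2=l^2$ there are infinitely many others, such as $(5,35)$ and $(17,31)$ for $l=5$. They need not decouple: for $l=13$, the resonant modes $(1,239)$ and $(-1,239)$ differ by a wave vector of $c^2$. Thus the linearized bifurcation equation is not diagonal in the basis of exponentials. The estimate of \S\ref{s:harm} is designed to apply without a list of the resonances.

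\section{The bifurcation equation}\label{s:bif}

\subsection{Formal reduction}

The solutions of \eqref{WW} are the critical points of the action
\[
\cA(U)=\iint\Bigl(\frac12\psi\,G(\eta)\psi+\frac\mu2\eta^2-\psi\,\partial_t\eta\Bigr).
\]
More precisely,
\begin{equation}\label{Omega}
\cA'(U)[Z]=\Omega(Z,F(U)),\qquad\text{where}\quad \Omega(Z,f)=\iint(Z_1f_2-Z_2f_1).
\end{equation}
The Taylor expansion of $G(\eta)$, see \cite{CS}, gives
\[
\cA=\tfrac12(A_0U,U)+\tfrac{\mu-1}2\iint\eta^2+H_3+H_4+\cdots,
\]
where $A_0U=(\eta+\partial_t\psi,\,|D|\psi-\partial_t\eta)$ and
\begin{align*}
H_3&=\frac12\iint\eta\bigl(|\nabla\psi|^2-(|D|\psi)^2\bigr),\\
H_4&=\frac12\iint\Bigl((\eta|D|\psi)\,|D|(\eta|D|\psi)+\eta^2(|D|\psi)\Delta\psi\Bigr).
\end{align*}
All the homogeneous terms are translation invariant, so their gradients preserve the space $\mathcal{T}$ of symmetric trigonometric polynomials. We have an orthogonal decomposition $\mathcal{T}=\cK\oplus A_0\mathcal{T}$, where $\cK=\bigoplus_{l\ge1}\cK_l$ is the kernel of $A_0$, and $\cK_l$ is the finite-dimensional space of symmetric pairs
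\begin{equation}\label{Kl}
Z=\bigl(v(x)\cos lt,\,-l^{-1}v(x)\sin lt\bigr),\qquad |D|v=l^2v .
\end{equation}
By \eqref{parity}, $\cK_1=\xR U_1$. There are no three-wave resonances, since $(l_1+l_2)^2>l_1^2+l_2^2$ for $l_1,l_2\ge1$. Hence $H_3$ vanishes on $\cK$, and $\nabla H_3(Z)\in A_0\mathcal{T}$ for $Z\in\cK$.

Let $\mu=1+\kappa\eps^2$ and $U=\eps Z+U^\perp$, with $Z\in\cK$ and $U^\perp\perp\cK$. The component of the equation $\nabla\cA=0$ orthogonal to $\cK$ determines $U^\perp$ as a formal series in $\eps$ whose coefficients are polynomial in $Z$, beginning with $-\eps^2A_0^{-1}\nabla H_3(Z)$. The component in $\cK$, divided by $\eps^3$, is then a formal equation
\begin{equation}\label{bif}
\nabla\cJ(Z)+O(\eps)=0,
\end{equation}
where $\cJ$ is the function on $\cK$ defined by
\begin{equation}\label{J}
\cJ(Z)=\frac\kappa2\iint Z_1^2+H_4(Z)-\frac12\bigl(\nabla H_3(Z),A_0^{-1}\nabla H_3(Z)\bigr).
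\end{equation}

We record how to evaluate the last term. The components of $\nabla H_3$ are
\[
F_\eta=\tfrac12\bigl(|\nabla\psi|^2-(|D|\psi)^2\bigr),\qquad
F_\psi=-\dive(\eta\nabla\psi)-|D|(\eta|D|\psi).
\]
Decompose them into time harmonics and eigenfunctions of $|D|$. Inverting a $2\times2$ matrix, we find that a component $F_\eta=\beta f\cos nt$, $F_\psi=\alpha f\sin nt$, with $n\ge1$ and $|D|f=qf$, contributes
\begin{equation}\label{rule}
\frac14\Bigl(\frac{(\alpha-n\beta)^2}{n^2-q}-\beta^2\Bigr)\int f^2
\end{equation}
to $\cJ$. The harmonic $n=0$ contributes $-\frac12\int\bar F_\eta^{\,2}$.

\subsection{The frequency correction}

\begin{lemm}\label{l:kappa}
The constant \eqref{kappa} satisfies $\kappa\ge5/36$. Moreover $\nabla\cJ(U_1)=0$ and $\cJ''(U_1)[U_1,U_1]=-\kappa/4$.
\end{lemm}

\begin{proof}
We have $\Theta(2s)=(1-s)P(s)/(2-s)$ with $P(s)=2-3s-3s^2+5s^3+3s^4$. For $|y|\le1/2$,
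\[
P(\tfrac12+y)=\tfrac9{16}-\tfrac34y+9y^2+11y^3+3y^4\ge\tfrac9{16}-\tfrac34y+\tfrac72y^2>\tfrac12 .
\]
Since $(2-s)(1+s)\le9/4$, it follows that $\Theta(2s)\ge\frac29(1-s^2)$ on $[0,1]$. Thus $\Theta(2a)+\Theta(2b)\ge2/9$, which is the first assertion.

Let $Z=U_1$, and let $f$ be a component of $c^2$ with $|D|f=qf$. Since $|\nabla c|^2-c^2=\frac12\Delta (c^2)$, this component gives $\bar F_\eta=-q^2f/8$ and, for $n=2$, $\alpha=q/2-q^2/4$ and $\beta=q^2/8$. Its contribution to $H_4$ is $\frac1{16}(q-1)\int f^2$. By \eqref{rule}, its total contribution to the quartic part of $\cJ$ is $-\frac1{16}\Theta(q)\int f^2$. Now $4c^2=(1+\cos2ax_1)(1+\cos2bx_2)$, $\Theta(0)=1$ and $\Theta(2)=0$. Hence
\[
\cJ(yU_1)=\frac{\kappa}{16}y^2-\frac{\kappa}{32}y^4\qquad(y\in\xR).
\]
Finally, $\nabla\cJ(U_1)$ has its spatial spectrum in $\{|\xi|\le3\}$, so it has no component in $\cK_l$ for $l\ge2$.
\end{proof}

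\begin{rema}
With $c=\cos x_1$, the same computation gives $\kappa=1/4$, which is Rayleigh's value.
\end{rema}

\subsection{The resonant harmonics}\label{s:harm}

The Hessian $\cJ''(U_1)$ only couples wave vectors at distance at most $2$. Since $|l^2-l'^2|\ge3$ for distinct positive integers, the spaces $\cK_l$ are mutually orthogonal for this form.

\begin{prop}\label{p:hessian}
For every $l\ge2$, the form $\cJ''(U_1)$ is positive definite on $\cK_l$.
\end{prop}

The coefficients of this form are four-wave interaction coefficients, of the kind computed in \cite{LHP,Zak}. What we need is a way of writing them that displays a sign. Set $\lambda=l^2$ and, for $q\in[\lambda-1,\lambda+1]$,
\[
s=\frac{q^2-\lambda^2-1}{2\lambda}\in[-1,1],\qquad y=\lambda+1-q\in[0,2].
\]

\begin{lemm}\label{l:formula}
For $l\ge2$ and $Z$ as in \eqref{Kl},
\begin{equation}\label{hess}
4\cJ''(U_1)[Z,Z]=2\kappa\int v^2+\int cv\,\Phi(|D|)(cv)-\frac1{8\lambda}\int\Delta(c^2)\Delta(v^2),
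\end{equation}
where
\begin{equation}\label{Phi}
\Phi(q)=\lambda(s+s^3)+\frac{\lambda(1-s)^2(1+s)y^2}{4\lambda-y^2}\ \ge\ \lambda(s+s^3).
\end{equation}
\end{lemm}

\begin{proof}
The left-hand side of \eqref{hess} is the part of $8\cJ(U_1+Z)$ which is quadratic in $v$. The first term of \eqref{J} gives $2\kappa\int v^2$. We have $\bar F_\eta=\frac18\Delta(c^2)+\frac1{8\lambda}\Delta(v^2)$, which gives the last term of \eqref{hess}. The remaining terms of $\nabla H_3$ that are quadratic in $c$ or in $v$ have the distinct time frequencies $2$ and $2l$, so they do not interact.

Let $f$ be a component of $cv$ with $|D|f=qf$. Its contribution to $8H_4$ is $\int f^2$ times
\[
(\lambda+1)q-1-\lambda^2=2\lambda-(\lambda+1)y .
\]
Since $2\nabla c\cdot\nabla v=(\Delta+1+\lambda^2)(cv)$, the corresponding component of $\nabla c\cdot\nabla v$ is $-\lambda sf$. The terms of $\nabla H_3$ that are bilinear in $(c,v)$ are therefore
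\begin{align*}
F_\eta&=-l(1+s)f\sin t\sin lt,\\
F_\psi&=l(1-s-y)f\cos t\sin lt+\bigl(\lambda(1-s)-y\bigr)f\sin t\cos lt .
\end{align*}
They have the harmonics $n_\pm=l\pm1$, with
\[
\beta_\pm=\pm\tfrac12l(1+s),\qquad \alpha_\pm=\tfrac12n_\pm\bigl(\pm l(1-s)-y\bigr),
\qquad e_\pm:=n_\pm^2-q=y\pm2l .
\]
By \eqref{rule}, we obtain \eqref{hess} with
\[
\Phi=2\lambda-(\lambda+1)y-\lambda(1+s)^2+2\sum_\pm\frac{n_\pm^2}{e_\pm}\Bigl(ls\pm\frac y2\Bigr)^2 .
\]
To simplify this, write $ls\pm y/2=-l(1-s)\pm e_\pm/2$ and expand the square. We have $n_+^2-n_-^2=4l$ and $\sum n_\pm^2e_\pm=2(\lambda+1)y+8\lambda$. Also, the relation $2(\lambda+1)y=2\lambda(1-s)+y^2$ gives
\[
\sum_\pm\frac{n_\pm^2}{e_\pm}=\frac{8\lambda-2(\lambda+1)y}{4\lambda-y^2}
=\frac{3+s}2+\frac{(1+s)y^2}{2(4\lambda-y^2)} .
\]
Now \eqref{Phi} follows from $6-(1+s)^2+(1-s)^2(3+s)-8(1-s)=s+s^3$.
\end{proof}

\begin{proof}[Proof of Proposition~\ref{p:hessian}]
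If $q=|\xi+k|$ with $|\xi|=\lambda$ and $k\in K$, then $\lambda s=\xi\cdot k$. Hence Lemma~\ref{l:formula} yields
\[
4\cJ''(U_1)[Z,Z]\ge2\kappa\int v^2+\sum_{|\xi|=|\xi'|=\lambda}S(\xi,\xi')\,\hat v(\xi)\,\hat v(-\xi'),
\]
with the real symmetric matrix
\[
S(\xi,\xi')=\frac1{16}\sum_{\substack{k,k'\in K\\ \xi+k=\xi'+k'}}
\Bigl(\xi\cdot k+\frac{(\xi\cdot k)^3}{\lambda^2}-\frac{|\xi-\xi'|^4}{8\lambda}\Bigr).
\]
The diagonal entries vanish because $K=-K$. The other entries are of two types.

\smallbreak
\noindent\emph{First type: $\xi'-\xi=2k$ with $k\in K$.} Then $|\xi'|=|\xi|$ forces $\xi\cdot k=-1$, and $|S|=(1+1/\lambda)^2/16$. This is at most $25/256$, and at most $50/648$ if $\lambda\ge9$.

\smallbreak
\noindent\emph{Second type: $\xi'-\xi=\pm(2a,0)$ or $\pm(0,2b)$.} Take for instance $(2a,0)$. Then $\xi_1=-a$, so $l$ is odd by \eqref{parity}, and $\lambda\ge9$. Summing over $k=(a,\pm b)$, and using $a^2(1+3b^2)\le4/3$, we find
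\[
|S|=\frac18\Bigl(a^2+\frac{3a^2b^2\xi_2^2+a^6}{\lambda^2}+\frac{2a^4}{\lambda}\Bigr)
\le\frac18\Bigl(\frac43+\frac1{81}+\frac29\Bigr)=\frac{127}{648}.
\]

The row of $\xi$ has one off-diagonal entry for each of the following conditions that is satisfied:
\[
|a\xi_1+b\xi_2|=1,\qquad |a\xi_1-b\xi_2|=1,\qquad |\xi_1|=a,\qquad |\xi_2|=b .
\]
Since $|\xi|\ge4$, the last two are incompatible. The first two together imply $\xi_1\xi_2=0$, which excludes each of the last two. So a row contains either two entries of the first type and no other, or at most one entry of each type. In both cases $\sum_{\xi'}|S(\xi,\xi')|\le177/648$. As $2\kappa\ge180/648$, Schur's test concludes the proof.
\end{proof}

\subsection{Approximate solutions}

By Lemma~\ref{l:kappa} and Proposition~\ref{p:hessian}, the Hessian $\cJ''(U_1)$ is a bijection of $\cK$. Therefore \eqref{bif} has a unique formal solution $Z=U_1+O(\eps)$ with coefficients in $\cK$. This defines a formal solution $\sum_{j\ge1}\eps^jU_j$ of \eqref{WW}, with $U_j\in\mathcal{T}$. From now on $\mu=1+\kappa\eps^2$ whenever $\eps$ is present, and
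\[
\Ua=\Ua(\eps)=\sum_{j=1}^{N_0}\eps^jU_j ,
\]
where $N_0\ge2$ will be chosen in \S\ref{s:end}. In every $C^m$ norm,
\begin{equation}\label{residual}
F(\Ua)=O(\eps^{N_0+1}),\qquad \partial_\eps\bigl(F(\Ua)\bigr)=O(\eps^{N_0}).
\end{equation}

The next lemma allows us to recognize $\cJ''(U_1)$ after a change of unknowns.

\begin{lemm}\label{l:invariant}
Let $Z(\eps)$ be a smooth family of smooth symmetric pairs such that $Z(0)\in\cK$ and $F'(\Ua)Z(\eps)=O(\eps^2)$. Then
\[
\Omega\bigl(Z(\eps),F'(\Ua)Z(\eps)\bigr)=\eps^2\cJ''(U_1)[Z(0),Z(0)]+O(\eps^3).
\]
\end{lemm}

\begin{proof}
The left-hand side is $\cA''(\Ua)[Z,Z]$. Write $\cA''(\Ua)=A_0+\eps A_1+\eps^2A_2+\cdots$, where $A_1=H_3''(U_1)$ and $A_2=\diag(\kappa,0)+H_4''(U_1)+H_3''(U_2)$. The hypothesis gives $A_0Z'(0)=-A_1Z(0)$. Hence the expansion begins with $\eps^2$ times
\[
\bigl(A_2Z(0),Z(0)\bigr)-\bigl(A_1Z(0),A_0^{-1}A_1Z(0)\bigr).
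\]
Since $U_2+A_0^{-1}\nabla H_3(U_1)\in\cK$ and $H_3$ vanishes on $\cK$, this is the Hessian of \eqref{J}.
\end{proof}

\section{Linearization}\label{s:lin}

\subsection{Pseudo-differential calculus}\label{s:calculus}

We denote by $\Psi^m$ the Fr\'echet space of classical pseudo-differential operators of order $m$ on $\xT^2$ which depend smoothly on $t\in\xT$. We allow homogeneous terms of degrees $m-j/2$, $j\ge0$. Write $Ae^{i\xi\cdot x}=\sum_{\xi'}A(\xi',\xi)e^{i\xi'\cdot x}$. If $A\in\Psi^m$ has principal symbol $a_m$, then (see \cite{RT})
\begin{equation}\label{entries}
\begin{aligned}
|\delta_\xi^\alpha A(\xi+\theta,\xi)|&\le C_{\alpha,j}\jb{\theta}^{-j}\jb{\xi}^{m-|\alpha|},\\
A(\xi+\theta,\xi)&=\hat a_m(\theta,\xi)+o(|\xi|^m)\quad\text{as }|\xi|\to\infty,
\end{aligned}
\end{equation}
where $\delta_\xi$ stands for the finite differences on $\Gamma$. The same holds for the $t$-derivatives, and the best constants are continuous seminorms. Composition is continuous. The commutator of two scalar operators gains one order. Conjugation by a diffeomorphism is a smooth function of the operator and of the diffeomorphism, its derivative with respect to the latter being a commutator with a vector field.

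We use the following known properties of the Dirichlet to Neumann operator. Set
\[
B=\frac{G(\eta)\psi+\nabla\eta\cdot\nabla\psi}{1+|\nabla\eta|^2},\qquad V=\nabla\psi-B\nabla\eta .
\]

\begin{theo}\label{t:DN}
i) For $\eta\in C^\infty$, $G(\eta)$ is a self-adjoint classical pseudo-differential operator, with terms of integer degrees and principal symbol
\[
\sqrt{(1+|\nabla\eta|^2)|\xi|^2-(\nabla\eta\cdot\xi)^2}.
\]
It stays in a bounded subset of $\Psi^1$ when $\eta$ stays in a bounded subset of $C^\infty$.

ii) Its derivative is $G'(\eta)[\zeta]\psi=-G(\eta)(\zeta B)-\dive(\zeta V)$.

iii) The map $\eta\mapsto G(\eta)$ is analytic from a neighborhood of $0$ in $H^{7/2}(\xT^2)$ to $\mathcal{L}(H^{7/2},H^{5/2})$.
\end{theo}

Part i) is Calder\'on's theorem. The uniformity comes with the proof by elliptic factorization, each step of which involves finitely many derivatives of $\eta$; see \cite[Ch.~7]{Taylor} and \cite[\S4]{AM}. Part ii) is due to Lannes \cite{Lannes,LannesBook}. Part iii) is contained in \cite[Theorem~1.2]{BMV}, whose proof applies to any flat torus (compare \cite{BBM}).

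Since $G(\eta+1)=G(\eta)$, part ii) gives $G(\eta)B=-\dive V$, whence
\[
G'(\eta)[\zeta]\psi=-[G(\eta),\zeta]B-\nabla\zeta\cdot V .
\]
The right-hand side is an operator of order one applied to $\psi$, and it is a smooth function of $(\eta,\zeta,G(\eta))\in C^\infty\times C^\infty\times\Psi^1$. Together with i), this shows that $\eta\mapsto G(\eta)$ is continuous from $C^\infty$ to $\Psi^1$, and then, by induction, that it is smooth.

\begin{rema}\label{r:finite}
We shall meet several smooth maps of $(U,\mu)\in C^\infty_+\times\xR$, defined near $(0,1)$, with values in $\Psi^m$ or $C^\infty$. By continuity at $(0,1)$, a given seminorm of such a map, or of one of its derivatives, is controlled by a single $C^j$ norm of $U$ and of the increments, when $\nm{U}_{C^j}+|\mu-1|$ is small. Except at $U=\Ua$, the proof uses only finitely many seminorms and derivatives. \emph{We fix an integer $j_0$ which is sufficient for all of them.} The operators, and the identities and estimates that we use, then extend by density to all $U$ near $0$ in $C^{j_0}_+$.
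\end{rema}

\subsection{Change of variables}\label{s:change}

Let $U$ be symmetric and small, and set $\cD=F'(U)=\partial_t-X'(U)$. In terms of $\dot\eta$ and of the good unknown $\dot\psi-B\dot\eta$ of Alinhac~\cite{Ali}, Theorem~\ref{t:DN}~ii) gives the well-known formula (see \cite{Lannes,BBHM})
\[
\begin{pmatrix}1&0\\-B&1\end{pmatrix}\cD\begin{pmatrix}1&0\\B&1\end{pmatrix}
=\begin{pmatrix}\partial_t+\dive(V\,\cdot\,)&-G(\eta)\\ \fa&\partial_t+V\cdot\nabla\end{pmatrix},
\]
where $\fa=\mu+\partial_tB+V\cdot\nabla B$. It holds whether or not $U$ is a solution.

Let $\chi(t,\cdot)$ be the diffeomorphisms of $\xT^2$ defined by
\[
\partial_t\chi=V(t,\chi),\qquad \chi(\pi/2,x)=x+(\mu-1)\Xi(x).
\]
Here $\Xi$ is a fixed vector field, to be chosen in Proposition~\ref{p:symbol}. It is a trigonometric polynomial, it is equivariant under the two reflections, and it is invariant under the translations by $(\pi/a,0)$ and $(0,\pi/b)$.

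Since $V$ is odd about $t=0$ and about $t=\pi$, every trajectory is even about these two times, and hence is $2\pi$-periodic. In particular $\chi(3\pi/2,\cdot)=\chi(\pi/2,\cdot)$. By uniqueness, $(t,x)\mapsto(t,\chi(t,x))$ commutes with the substitutions \eqref{subst} and with $t\mapsto-t$. Set $\fj=\det\partial_x\chi$ and
\[
\cC(\dot\eta,\dot\psi)=(\vartheta,u):=\bigl(\fj\,\dot\eta\circ\chi,\ (\dot\psi-B\dot\eta)\circ\chi\bigr).
\]
Then $\cC$ preserves $\Omega$ and the two symmetry classes, and
\begin{equation}\label{lagr}
\cC\cD\cC^{-1}(\vartheta,u)=\bigl(\partial_t\vartheta-Nu,\ \partial_tu+\vartheta/\rho\bigr),
\end{equation}
where
\[
\rho=\frac{\fj}{\fa\circ\chi},\qquad Nu=\fj\,\bigl(G(\eta)(u\circ\chi^{-1})\bigr)\circ\chi .
\]
The operator $N\in\Psi^1$ is self-adjoint, and we denote its principal symbol by $\fn$. If the right-hand side of \eqref{lagr} equals $(g_1,g_2)$, then
\begin{equation}\label{second}
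\vartheta=\rho(g_2-\partial_tu),\qquad Lu=\partial_t(\rho g_2)-g_1,
\end{equation}
where
\[
L=L(U,\mu):=\partial_t\,\rho\,\partial_t+N .
\]

\subsection{An operator which almost commutes with $\cD$}

We do not reduce $\cD$ to constant coefficients. It will be enough to have an elliptic operator that commutes with $\cD$ up to a smoothing error. In the rest of the paper,
\[
\tau=130 .
\]

\begin{prop}\label{p:Lambda}
There is a $2\times2$ matrix of operators $\Lambda=\Lambda(U,\mu)\in\Psi^1$, depending smoothly on $(U,\mu)$, which preserves the two symmetry classes and satisfies $\Lambda(0,1)=\jb{D}I$. Moreover, $[\cD,\Lambda]$ is a smooth function of $(U,\mu)$ with values in $\Psi^{-4\tau}$.
\end{prop}

\begin{proof}
We compute modulo operators of a fixed, sufficiently negative order. Inverses are understood as parametrices with finitely many terms, so that every operation below is smooth in $(U,\mu)$.

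\smallbreak
\noindent{\sc Step} 1: Diagonalization. Let $P\in\Psi^{1/2}$ have the symbol $(\fn/\rho)^{1/2}$ for $\xi\ne0$, and $1$ for $\xi=0$. Then $P^2-\rho^{-1}N\in\Psi^0$. In the unknowns $\vartheta/\rho\pm iPu$, the operator \eqref{lagr} becomes
\[
\partial_t+i\diag(P,-P)+Q,\qquad Q\in\Psi^0 .
\]
Suppose that the off-diagonal part $Q'$ of $Q$ has order $m\le0$. Let
\[
Y=-\bigl(2i\diag(P,-P)\bigr)^{-1}Q'\in\Psi^{m-1/2}.
\]
After conjugation by $I+Y$, the off-diagonal part has order $m-1/2$. In finitely many steps we arrive at $\diag(\partial_t+iP_+,\partial_t-iP_-)$ with $P_\pm-P\in\Psi^0$.

\smallbreak
\noindent{\sc Step} 2: Averaging. Consider a scalar operator $\partial_t+iH+R$, where $H\in\Psi^{1/2}$ is independent of $t$, and $R\in\Psi^m$ has $m\le1/2$ and $\bar R=0$. Let $Y\in\Psi^m$ solve $\partial_tY=-R$, $\bar Y=0$. The derivation $A\mapsto[A,Y]$ sends $\partial_t$ to $-R$ and lowers the order of scalar operators by at least $1/2$. Modulo negligible operators, its exponential is therefore a finite sum, and is an automorphism of the Lie algebra spanned by $\partial_t$ and $\Psi^{1/2}$. It sends $\partial_t+iH+R$ to $\partial_t+iH+R'$ with $R'\in\Psi^{m-1/2}$. We add the mean of $R'$ to $iH$ and repeat.

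This gives automorphisms which send $\partial_t\pm iP_\pm$ to $\partial_t\pm iH_\pm$, with $H_\pm$ independent of $t$ and $H_\pm-\bar P\in\Psi^0$. The preimage $\Lambda_\pm$ of $H_\pm$ commutes with $\partial_t\pm iP_\pm$, and $\Lambda_\pm-\bar P\in\Psi^0$.

\smallbreak
\noindent{\sc Step} 3: Return to the original unknowns. The matrix $\diag(\Lambda_+^2,\Lambda_-^2)$ equals $\bar P^2I$ modulo $\Psi^{1/2}$. This remains true when we undo the conjugations by $I+Y$. The passage to $(\vartheta,u)$ is a conjugation by a constant matrix and by $\diag(\rho^{-1},P)$, so it produces a matrix in $\Psi^1$. Conjugating by $\cC$, we obtain $\Lambda\in\Psi^1$ with the required commutator.

For $(U,\mu)=(0,1)$ we have $P=\jb{D}^{1/2}$ and $Q$ is smoothing, so $\Lambda(0,1)-\jb{D}I$ is negligible. We subtract this fixed operator from $\Lambda$. Finally, $\cD$ commutes with \eqref{subst} and with complex conjugation, and it anticommutes with the reversal $Z\mapsto(Z_1(-t),-Z_2(-t))$. We may therefore replace $\Lambda$ by the average of its conjugates under the finite group that these maps generate.
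\end{proof}

\section{The small divisor condition}\label{s:small}

\subsection{Monotonicity and the measure estimate}

For $z=(l,\xi)\in\xZ\times\Gamma$ set
\[
p(z)=|\xi|-l^2,\qquad w(z)=(1+l^2+|\xi|)^{1/2}.
\]
We use the same letters for the corresponding Fourier multipliers. Let $\cH^\sigma$ be the space of real distributions $u$, odd in $t$ and invariant under \eqref{subst}, such that $w^\sigma u\in L^2$. The operator $L$ defines a bounded symmetric form on $\cH^1$.

From now on $\eps_0>0$ is small and $\eps\in I=[\eps_0/2,\eps_0]$. No constant depends on $\eps_0$, or on the number $\gamma$ introduced below.

\begin{prop}\label{p:mono}
There are $c_0>0$ and operators $\hat T(\eps)$, $\eps\in I$, which are uniformly bounded on each $\cH^\sigma$ together with their inverses, with the following property. Set
\[
\hat L(\eps,W)=\hat T(\eps)^*\,L\bigl(\Ua(\eps)+W,\,1+\kappa\eps^2\bigr)\,\hat T(\eps).
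\]
Let $W\colon I\to C^{j_0}_+$ be a curve whose supremum and Lipschitz constant are at most $\eps_0^3$. Then, for $\eps<\eps'$ in $I$ and every trigonometric polynomial $u\in\cH^1$,
\[
\bigl(\hat L(\eps',W(\eps'))u,u\bigr)-\bigl(\hat L(\eps,W(\eps))u,u\bigr)\ge c_0\eps_0(\eps'-\eps)\nm{u}_{\cH^1}^2 .
\]
\end{prop}

Before proving this, we draw the consequence that we need. Let $\Pi_R$ be the orthogonal projection of $\cH^0$ onto the modes with $w\le R$. Its rank is $O(R^5)$.

\begin{defi}\label{d:adm}
The pair $(\eps,W)$ is $\gamma$-admissible if, for every $R\in\{1,2,4,\dots\}$, all the eigenvalues of $\Pi_R\hat L(\eps,W)\Pi_R$ on the range of $\Pi_R$ have modulus at least $\gamma R^{-6}$.
\end{defi}

\begin{coro}\label{c:measure}
For a curve $W$ as in Proposition~\ref{p:mono}, the set of $\eps\in I$ such that $(\eps,W(\eps))$ is $\gamma$-admissible is closed, and its complement in $I$ has measure at most $C\gamma/\eps_0$.
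\end{coro}

\begin{proof}
By the min-max principle, each ordered eigenvalue is a continuous function of $\eps$ which increases at a rate at least $c_0\eps_0$. It thus excludes an interval of length at most $2\gamma R^{-6}/(c_0\eps_0)$. Sum over the $O(R^5)$ eigenvalues, and then over $R$.
\end{proof}

The rest of this section contains the proof of Proposition~\ref{p:mono}.

\subsection{The mean frequency of short waves}

We first take $U=\Ua$ and expand in $\eps$. Since $V=-\eps\sin t\,\nabla c+O(\eps^2)$,
\[
\chi=x+\eps\cos t\,\nabla c+\eps^2\chi_2+O(\eps^3),
\]
where $\chi_2$ is a trigonometric polynomial. Likewise
\begin{gather*}
\rho=1+\eps\rho_1\cos t+\eps^2\rho_2+O(\eps^3),\qquad
\frac{\fn}{|\xi|}=1+\eps n_1\cos t+\eps^2n_2+O(\eps^3),\\
\log\frac{\fn}{\rho|\xi|}=\eps h_1\cos t+\eps^2h_2+O(\eps^3).
\end{gather*}
The coefficients depend on $\xi$ only through $\nu=\xi/|\xi|$, and those of index $1$ do not depend on $t$. Set
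\begin{equation}\label{m}
\fm(x,\nu)=\bar h_2+\tfrac18h_1^2=\bar n_2-\bar\rho_2-\tfrac12h_1\rho_1-\tfrac18h_1^2 .
\end{equation}
The second expression follows from $h_1=n_1-\rho_1$ and $\bar h_2=\bar n_2-\bar\rho_2-\frac14(n_1^2-\rho_1^2)$. The local frequency of a short wave is $(\fn/\rho)^{1/2}$, and its mean in time is $|\xi|^{1/2}\bigl(1+\frac12\eps^2\fm+O(\eps^3)\bigr)$.

\begin{prop}\label{p:symbol}
The vector field $\Xi$ can be chosen so that $\fm(x,\nu)\ge1/288$ for all $x$ and $\nu$.
\end{prop}

\begin{proof}
The effect of $\Xi$ is to add $\kappa\Xi$ to $\chi_2$. We choose it so that $\bar\chi_2=\frac1{16}\nabla(c^2)$. By the symmetries of $\chi$, it then has the properties required in \S\ref{s:change}.

Let $\mathsf{g}$ be the metric of the surface in the parametrization $x\mapsto(\chi,\eta\circ\chi)$. By Theorem~\ref{t:DN}~i),
\begin{equation}\label{three}
\frac{\fn}{\rho|\xi|}=(\fa\circ\chi)\,\bigl(1+|\nabla\eta|^2\circ\chi\bigr)^{1/2}\,(\mathsf{g}^{-1}\nu\cdot\nu)^{1/2}.
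\end{equation}
We have $\fa\circ\chi=\mu+\partial_t(B\circ\chi)$ and $B\circ\chi=-\eps c\sin t+O(\eps^2)$. With $c''$ the Hessian matrix of $c$,
\[
\mathsf{g}=I+2\eps\cos t\,c''+\eps^2\Bigl(\cos^2t\,\bigl((c'')^2+\nabla c\otimes\nabla c\bigr)
+\partial_x\chi_2+{}^t\partial_x\chi_2\Bigr)+O(\eps^3).
\]
Let the subscripts $\nu$ and $\perp$ denote derivatives along $\nu$ and along a unit vector orthogonal to it. The three factors of \eqref{three} contribute $-c$, $0$ and $-c_{\nu\nu}$ to $h_1$. Their contributions to $\bar h_2$ are
\[
\kappa-\tfrac14c^2,\qquad \tfrac14|\nabla c|^2,\qquad
\tfrac14\bigl(c_{\nu\nu}^2+3c_{\nu\perp}^2-c_\nu^2\bigr)-\nu\cdot\partial_\nu\bar\chi_2 .
\]
Now $8\,\nu\cdot\partial_\nu\bar\chi_2=cc_{\nu\nu}+c_\nu^2$ and $c_{\nu\nu}=-c-c_{\perp\perp}$. Hence $h_1=c_{\perp\perp}$ and
\begin{align*}
8\fm&=8\kappa+3c_{\perp\perp}^2+5cc_{\perp\perp}+c^2+6c_{\nu\perp}^2+2c_\perp^2-c_\nu^2\\
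&\ge8\kappa-\tfrac{13}{12}c^2-|\nabla c|^2 .
\end{align*}
Since $c^2+|\nabla c|^2\le1$, Lemma~\ref{l:kappa} gives $8\fm\ge\frac{10}9-\frac{13}{12}=\frac1{36}$.
\end{proof}

\subsection{Normal form}

We now identify operators on $\xT\times\xT^2$ with their matrices $A(z',z)$. A matrix has \emph{finite band} if $A(z+\theta,z)$ vanishes for $\theta$ outside a finite set. Put
\[
|A|_m=\sup_{\theta,z}\,(1+|\theta|)^6\Bigl(w(z)^{-m}|A(z+\theta,z)|+w(z)^{1-m}|\delta_zA(z+\theta,z)|\Bigr).
\]
By Schur's test, the norm of $A$ as a form on $\cH^1$ is at most $C|A|_2$.

Call $Y$ a \emph{generator} if it preserves the symmetries that define $\cH^\sigma$, and if $Y=S+S'$, where both terms have finite band, $S^*=-S$, $|S|_1<\infty$, and $S'$ has bounded entries. For a generator we write
\[
\mathcal{L}_YA=Y^*A+AY .
\]
In $\mathcal{L}_SA=[A,S]$, each entry is a sum of products in which one factor carries a finite difference. It is therefore bounded by $C|A|_2(1+|\theta|)^{-5}w^2$. Consequently
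\begin{equation}\label{Lie}
|(\mathcal{L}_YA\,u,v)|\le C|A|_2\nm{u}_{\cH^1}\nm{v}_{\cH^1}.
\end{equation}

Write $L(\Ua,\mu)=L_0+\eps L_1+\eps^2L_2+\cdots$. Then $L_0=p$. The matrices $L_1$ and $L_2$ have finite band, because $U_1$, $U_2$ and $\chi_2$ are trigonometric polynomials. Moreover $L_1(z',z)=0$ unless $z'-z\in\{\pm1\}\times K$. By \eqref{entries} and Remark~\ref{r:finite}, for a curve $W$ as in Proposition~\ref{p:mono},
\begin{equation}\label{Taylor}
L(\eps):=L(\Ua+W(\eps),\mu)=L_0+\eps L_1+\eps^2L_2+L_3(\eps),
\end{equation}
where, in the norm $|\cdot|_2$, $L_3$ is $O(\eps_0^3)$ on $I$ and has Lipschitz constant $O(\eps_0^2)$. For $W=0$ the corresponding bounds hold on all of $[0,\eps_0]$.

Functions in $\cH^\sigma$ are odd in $t$, so only the entries with $l,l'\ne0$ matter. The other entries of the generators below are set equal to zero.

\smallbreak
\noindent\emph{The first generator.} Let $\varphi$ be a smooth function of $|\xi|/l^2$, with values in $[0,1]$, supported in $(1/2,2)$ and equal to $1$ on $[2/3,3/2]$. Write $p,\varphi$ for the values at $z$, and $p',\varphi'$ for those at $z'$. On the band of $L_1$ we have $|p'-p|\ge|l|+|l'|-1\ge2$. Define
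\[
Y_1(z',z)=-L_1(z',z)\Bigl(\frac{\varphi\varphi'}{p'-p}+(1-\varphi\varphi')\frac{p'}{p^2+p'^2}\Bigr).
\]
The first part, which we call $S_1$, is skew-adjoint. On its support $|\xi|$, $l^2$ and $w^2$ are comparable, so \eqref{entries} gives $|\delta_z^\alpha S_1(z+\theta,z)|\le C_\alpha w^{1-|\alpha|}$. The second part is bounded, since $|p|+|p'|\ge w^2/C$ on its support. The factor in parentheses is real, and is unchanged when the sign of $l$, $\xi_1$ or $\xi_2$ is reversed in both arguments. So $Y_1$ is a generator, and direct substitution gives
\[
\mathcal{L}_{Y_1}L_0=-L_1 .
\]

\smallbreak
\noindent\emph{The second generator.} Let $M_1=L_2+\frac12\mathcal{L}_{Y_1}L_1$, a self-adjoint matrix of finite band. Let $\tilde\varphi$ be a second smooth cutoff in $|\xi|/l^2$, supported in $(3/4,4/3)$ and equal to $1$ near $1$, multiplied by the indicator function of $\{|l|\ge l_0\}$. If $l_0$ is large, then near the support of $\tilde\varphi$ we have $M_1=L_2+\frac12[L_1,S_1]$. There, the entries of $M_1$ are $O(w^2)$, their differences are $O(w)$, and $|p'-p|\ge w/C$ on the band of $M_1$ when $l'\ne l$. Hence
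\[
S_2(z',z)=-\frac{\tilde\varphi\tilde\varphi'M_1(z',z)}{p'-p}\quad(l'\ne l),\qquad S_2(z',z)=0\quad(l'=l),
\]
is a skew-adjoint generator. With a constant $C_0>0$ to be chosen, set
\begin{gather*}
Y_2=S_2+C_0\,p/w^2,\qquad M_0=M_1+\mathcal{L}_{S_2}L_0,\\
M=M_1+\mathcal{L}_{Y_2}L_0=M_0+2C_0\,p^2/w^2 .
\end{gather*}

\begin{lemm}\label{l:M0}
Suppose that $|l|\to\infty$ and $|\xi|/l^2\to1$. Then $M_0(z',z)$ eventually vanishes for $l'\ne l$, and
\[
M_0\bigl((l,\xi+\theta),(l,\xi)\bigr)=|\xi|\bigl(\hat\fm(\theta,\nu)+o(1)\bigr).
\]
\end{lemm}

\begin{proof}
For $l'\ne l$ the entry is $(1-\tilde\varphi\tilde\varphi')M_1(z',z)$, which proves the first assertion. Let $z''=(l,\xi+\theta)$. Then
\[
M_0(z'',z)=L_2(z'',z)+\frac12\sum_{z'}L_1(z'',z')L_1(z',z)\Bigl(\frac1{p-p'}+\frac1{p''-p'}\Bigr).
\]
The sum runs over $z'=(l+\sigma,\xi+k)$, with $\sigma=\pm1$, $k\in K$ and $k':=\theta-k\in K$. By \eqref{entries}, $L_2(z'',z)/l^2$ is the Fourier coefficient of $\bar n_2-\bar\rho_2$ at $\theta$, up to $o(1)$. Next,
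\[
2L_1(z',z)=l^2\alpha-\sigma l\hat\rho_1(k),\qquad 2L_1(z'',z')=l^2\alpha'-\sigma l\hat\rho_1(k'),
\]
where $\alpha=\hat h_1(k,\nu)+o(1)$ and $\alpha'=\hat h_1(k',\nu)+o(1)$ \emph{do not depend on $\sigma$}. Finally,
\[
p-p'=2\sigma l+1-\nu\cdot k+o(1),\qquad p''-p'=2\sigma l+1+\nu\cdot k'+o(1),
\]
so that
\[
\frac12\Bigl(\frac1{p-p'}+\frac1{p''-p'}\Bigr)=\frac{\sigma}{2l}-\frac{1+\frac12\nu\cdot(k'-k)+o(1)}{4l^2}.
\]
The terms of size $l^3$ cancel in the sum over $\sigma$. What remains is $l^2$ times
\[
-\sum_{k+k'=\theta}\Bigl(\frac{\alpha\hat\rho_1(k')+\alpha'\hat\rho_1(k)}4
+\frac{\alpha\alpha'}8\bigl(1+\tfrac12\nu\cdot(k'-k)\bigr)\Bigr)+o(1).
\]
The term containing $\nu\cdot(k'-k)$ is $o(1)$, by antisymmetry in $(k,k')$. We are left with the Fourier coefficient of $-\frac12h_1\rho_1-\frac18h_1^2$, and the lemma follows from \eqref{m}.
\end{proof}

Define $T(\eps)$ by
\[
\partial_\eps T=Y(\eps)T,\qquad T(0)=\mathrm{Id},\qquad Y(\eps)=Y_1+2\eps Y_2 .
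\]
The operator $Y(\eps)$ maps $\cH^{\sigma+1}$ to $\cH^\sigma$, and $w^\sigma Y(\eps)w^{-\sigma}$ is skew-adjoint up to a bounded operator. By the usual energy estimates, $T(\eps)^{\pm1}$ exist and are uniformly bounded on every $\cH^\sigma$, and $T(\eps)-\mathrm{Id}$ is $O(\eps)$ from $\cH^{\sigma+1}$ to $\cH^\sigma$. By \eqref{Lie} and \eqref{Taylor}, for smooth $u,v$ and almost every $\eps$,
\begin{equation}\label{derivative}
\frac{d}{d\eps}\bigl(L(\eps)Tu,Tv\bigr)=2\eps\,(MTu,Tv)+O(\eps_0^2)\nm{u}_{\cH^1}\nm{v}_{\cH^1}.
\end{equation}
Indeed, in $\partial_\eps L+\mathcal{L}_{Y}L$ the term of order $0$ is $L_1+\mathcal{L}_{Y_1}L_0=0$, and the term of order $1$ is $2\eps M$.

\subsection{Positivity}

Let $e=-c(x)\sin t$ be the second component of $U_1$.

\begin{lemm}\label{l:positive}
We have $(Me,e)<0$. If $C_0$ is large enough, there is $c_1>0$ such that $(Mu,u)\ge c_1\nm{u}^2_{\cH^1}$ for all $u\in\cH^1$ with $(Mu,e)=0$.
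\end{lemm}

\begin{proof}
{\sc Step} 1: The kernel of $L_0$. Take $W=0$, and let $Z^0=(-\partial_tu^0,u^0)\in\cK$. Set $u=T(\eps)u^0$. Then
\[
L(\eps)u=\eps(L_1+L_0Y_1)u^0+O(\eps^2)=-\eps Y_1^*L_0u^0+O(\eps^2)=O(\eps^2).
\]
By \eqref{lagr}, the family $Z(\eps)=\cC^{-1}(-\rho\,\partial_tu,u)$ satisfies $\cC\cD Z=(-Lu,0)$ and $\Omega(Z,\cD Z)=(Lu,u)$. On the other hand, integrating \eqref{derivative} gives $(Lu,u)=\eps^2(Mu^0,u^0)+O(\eps^3)$. By Lemma~\ref{l:invariant},
\[
(M_0u^0,u^0)=(Mu^0,u^0)=\cJ''(U_1)[Z^0,Z^0].
\]
Thus $(Me,e)=-\kappa/4$. The spaces $\cK_l$ are orthogonal for this form, and $M_0$ is bounded on $\cH^1$. So Proposition~\ref{p:hessian} shows that
\begin{equation}\label{poskernel}
u\in\cH^1\setminus\{0\},\quad pu=0,\quad (M_0u,e)=0\quad\Longrightarrow\quad (M_0u,u)>0 .
\end{equation}

\smallbreak
\noindent{\sc Step} 2: High frequencies. Suppose that $v_n\rightharpoonup0$ and $pw^{-2}v_n\to0$ in $\cH^1$. Then $v_n\to0$ in $L^2$. Up to an error tending to $0$ in $\cH^1$, the spectrum of $v_n$ lies in a region where $|l|\to\infty$ and $|\xi|/l^2\to1$. By Lemma~\ref{l:M0}, in $(M_0v_n,v_n)$ we may replace $M_0$ by the operator with symbol $\fm(x,\nu)|\xi|$, up to $o(1)$. Proposition~\ref{p:symbol} and G\aa rding's inequality on $\xT^2$ give a constant $c_2>0$ such that
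\begin{equation}\label{poshigh}
(M_0v_n,v_n)\ge c_2\nm{v_n}^2_{\cH^1}-o(1).
\end{equation}

\smallbreak
\noindent{\sc Step} 3: Conclusion. Note that $(Mu,e)=(M_0u,e)$ does not depend on $C_0$. If the lemma were false, there would be unit vectors $u_n\in\cH^1$ with
\[
(M_0u_n,e)=0,\qquad (M_0u_n,u_n)+2n\nm{pw^{-2}u_n}_{\cH^1}^2\le1/n .
\]
Then $pw^{-2}u_n\to0$ in $\cH^1$. Along a subsequence $u_n=u+v_n$ with $v_n\rightharpoonup0$, $pu=0$ and $(M_0u,e)=0$. Since
\[
(M_0u_n,u_n)=(M_0u,u)+(M_0v_n,v_n)+o(1),
\]
\eqref{poskernel} and \eqref{poshigh} force $u=0$ and $v_n\to0$ in $\cH^1$. This is a contradiction.
\end{proof}

\subsection{Proof of Proposition~\ref{p:mono}}

It remains to deal with the single negative direction $e$. Write a smooth $u$ as $\alpha e+v$ with $(Mv,e)=0$, and set
\[
\hat T(\eps)u=T(\eps)\bigl((\eps_0/\eps)^2\alpha e+v\bigr).
\]
Both $e$ and $Me$ are trigonometric polynomials. Hence $\hat T^{\pm1}$ are uniformly bounded on each $\cH^\sigma$. For the same reason, $Te=e+O(\eps)$ in $\cH^1$ and $(MTv,e)=O(\eps)\nm{v}_{\cH^1}$. By Lemma~\ref{l:positive}, $(MTv,Tv)\ge c_3\nm{v}_{\cH^1}^2$ for small $\eps$, with $c_3>0$.

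Let $f_0=(LTe,Te)$, $f_1=(LTe,Tv)$ and $f_2=(LTv,Tv)$. By \eqref{derivative}, almost everywhere on $I$,
\[
f_0'=2\eps(Me,e)+O(\eps_0^2),\qquad f_1'=O(\eps_0^2)\nm{v}_{\cH^1},\qquad f_2'\ge c_3\eps\nm{v}_{\cH^1}^2 .
\]
Moreover,
\[
f_0=\eps^2(Me,e)+O(\eps_0^3),\qquad f_1=O(\eps_0^3)\nm{v}_{\cH^1}.
\]
For $W=0$ these two relations follow by integration from $\eps=0$, and $W$ changes $L$ only by $O(\eps_0^3)$. Now
\[
(\hat Lu,u)=(\eps_0/\eps)^4\alpha^2f_0+2(\eps_0/\eps)^2\alpha f_1+f_2 .
\]
This is a Lipschitz function of $\eps$, and its derivative is at least
\[
-2\eps(\eps_0/\eps)^4(Me,e)\,\alpha^2+c_3\eps\nm{v}_{\cH^1}^2-C\eps_0^2\nm{u}^2_{\cH^1}.
\]
Since $(Me,e)<0$, this is at least $c_0\eps_0\nm{u}_{\cH^1}^2$ for small $\eps_0$. \qed

\section{Inversion of the linearized operator}\label{s:inv}

Let $\sH^\sigma=L^2(\xT;H^\sigma(\xT^2))$, with the norm $\nm{Z}_\sigma=\nm{\jb{D}^\sigma Z}_{L^2}$. In this section $\gamma$ is small, $\nm{W}_{C^{j_0}}\le\eps_0^3$, the pair $(\eps,W)$ is $\gamma$-admissible, and $\cD=F'(\Ua+W)$.

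\begin{prop}\label{p:inverse}
i) If $Z\in\sH_+^{-2\tau}$ and $\cD Z\in\sH^0$, then $\nm{Z}_{-2\tau}\le C\gamma^{-8}\nm{\cD Z}_0$.

ii) For every $f\in\sH_-^{2\tau}$ there is a unique $Z\in\sH^0_+$ with $\cD Z=f$. It satisfies $\nm{Z}_0\le C\gamma^{-2}\nm{f}_{2\tau}$.
\end{prop}

Admissibility by itself only gives an estimate with an error term.

\begin{lemm}\label{l:weak}
If $Z\in\sH^\tau_+$ and $\cD Z\in\sH^\tau$, then for all $h\in(0,1]$,
\begin{equation}\label{weak}
\nm{Z}_0\le C\gamma^{-1}h^{-1/4}\bigl(\nm{\cD Z}_\tau+h^2\nm{Z}_\tau\bigr).
\end{equation}
\end{lemm}

\begin{proof}
Let $(\vartheta,u)=\cC Z$ and $g=\cC\cD Z$. Write the operator \eqref{lagr} as $(1+\partial_t)-A$, where $A$ has order one in $x$, and let $E=(1+\partial_t)^{-1}$, which gains one derivative in $t$. By iteration,
\[
(\vartheta,u)=\sum_{j<65}(EA)^jEg+(EA)^{65}(\vartheta,u).
\]
Taking the symmetric parts of the two terms, we obtain $u=u'+u''$ with
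\[
\nm{u'}_{\cH^1}\le C\nm{g}_\tau,\qquad \nm{u''}_{\cH^{65}}\le C\nm{Z}_\tau .
\]
Hence $\tilde u=\hat T^{-1}u$ satisfies
\[
\nm{(1-\Pi_R)\tilde u}_{\cH^1}\le C\bigl(\nm{g}_\tau+R^{-64}\nm{Z}_\tau\bigr).
\]
By \eqref{second}, $\nm{\hat L\tilde u}_{\cH^{-1}}\le C\nm{g}_0$. Admissibility then gives
\[
\nm{\Pi_R\tilde u}_{\cH^1}\le\gamma^{-1}R^8\nm{\hat L\Pi_R\tilde u}_{\cH^{-1}}
\le C\gamma^{-1}R^8\bigl(\nm{g}_0+\nm{(1-\Pi_R)\tilde u}_{\cH^1}\bigr).
\]
By \eqref{second} again, $\nm{Z}_0\le C(\nm{u}_{\cH^1}+\nm{g}_0)$. It remains to take $R$ comparable to $h^{-1/32}$.
\end{proof}

The last term of \eqref{weak} is harmless for functions that are localized in frequency. The operator $\Lambda$ provides a localization which is compatible with the equation.

\begin{proof}[Proof of Proposition~\ref{p:inverse}]
Let $A=\Lambda^\tau$. By Proposition~\ref{p:Lambda}, $[\cD,A]$ is bounded from $\sH^{-\tau}$ to $\sH^{2\tau}$. For $|\sigma|\le4\tau$ and small $\eps_0$, the norm of $A-\jb{D}^\tau$ from $\sH^{\sigma+\tau}$ to $\sH^\sigma$ is at most $1/2$. A Neumann series shows that $J_h=(1+hA)^{-1}$ exists for $0<h\le1$, with
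\[
\nm{J_hZ}_\sigma+h\nm{J_hZ}_{\sigma+\tau}\le C\nm{Z}_\sigma\qquad(|\sigma|\le4\tau).
\]
It preserves the symmetry classes, it tends strongly to the identity as $h\to0$, and $[\cD,J_h]=-hJ_h[\cD,A]J_h$.

Let $Z\in\sH_+^0$ with $f=\cD Z\in\sH^{2\tau}$. Put
\[
Z_h=(J_{h/2}-J_h)Z=\tfrac h2J_hAJ_{h/2}Z .
\]
Then $\nm{Z_h}_\tau\le Ch^{-1}\nm{Z}_0$ and $\nm{\cD Z_h}_\tau\le Ch(\nm{f}_{2\tau}+\nm{Z}_0)$. Applying \eqref{weak} to $Z_h$, and in the same way to $J_hZ$, we find
\begin{align*}
\nm{Z_h}_0&\le C\gamma^{-1}h^{3/4}\bigl(\nm{f}_{2\tau}+\nm{Z}_0\bigr),\\
\nm{J_hZ}_0&\le C\gamma^{-1}\bigl(h^{-1/4}\nm{f}_{\tau}+h^{3/4}\nm{Z}_0\bigr).
\end{align*}
Now $Z=J_hZ+\sum_{j\ge0}Z_{2^{-j}h}$. With $h=\gamma^4$, the terms containing $\nm{Z}_0$ can be absorbed, and we obtain
\begin{equation}\label{apriori}
\nm{Z}_0\le C\gamma^{-2}\nm{\cD Z}_{2\tau}.
\end{equation}

Next let $Z$ be as in i), and set $Z'=J_h^2Z\in\sH_+^0$. We have
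\[
\cD Z'=J_h^2\cD Z-hJ_h[\cD,A]Z'-hJ_h^2[\cD,A](1+hA)Z',
\]
so $\nm{\cD Z'}_{2\tau}\le Ch^{-2}\nm{\cD Z}_0+Ch\nm{Z'}_0$. Apply \eqref{apriori} to $Z'$, with $h=\gamma^3$. Since $\nm{Z}_{-2\tau}\le C\nm{Z'}_0$, this proves i).

The form $\Omega$ puts $\sH^\sigma_+$ and $\sH_-^{-\sigma}$ in duality, and $\Omega(Z,\cD Z')$ is symmetric in $(Z,Z')$ by \eqref{Omega}. Given $f\in\sH_-^{2\tau}$, consider the linear form $\cD Z'\mapsto\Omega(Z',f)$, for $Z'$ smooth and symmetric. By i), it is well defined and bounded for the norm of $\sH^0_-$. It is therefore represented by some $Z\in\sH^0_+$, and then $\cD Z=f$. Uniqueness and the estimate follow from \eqref{apriori}.
\end{proof}

\section{Paralinearization and existence of standing waves}\label{s:para}

In this section we prove the following statement.

\begin{prop}\label{p:dyadic}
For every $n\ge1$ there is $\eps_n>0$ with the following property. If $\eps_0\le\eps_n$, then for all $\eps\in I$ outside a relatively open set of measure at most $\eps_0^n$, System~\eqref{WW} with $\mu=1+\kappa\eps^2$ has a solution $U\in C_+^\infty$ such that $\nm{U-\sum_{j\le n}\eps^jU_j}_{C^n}\le\eps^n$.
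\end{prop}

\begin{proof}[Proof of Theorem~\ref{t:main}, assuming Proposition~\ref{p:dyadic}]
We may assume that $\eps_n$ decreases to $0$ and that $\eps_n\sum_{j\le n}\nm{U_j}_{C^n}\le1$. On each interval $(2^{-i-1},2^{-i}]$ with $i$ large, apply the proposition with the largest $n$ such that $2^{-i}\le\eps_n$. This defines $\cE$ and $U^\eps$. Since $n\to\infty$ with $i$, we obtain i) and ii). For $m\le n$ we have $\nm{U^\eps-\sum_{j\le m}\eps^jU_j}_{C^m}\le2\eps^m$. As $m$ is arbitrary, this implies iii).
\end{proof}

We fix $n$ and set $r=\max(n,j_0)+2$. The solution will be found in one of the Hilbert spaces
\[
\sE^\sigma=H^r(\xT;H^\sigma(\xT^2)).
\]
For $\sigma\ge r$ they embed in $C^n\cap C^{j_0}$. Constants may now depend on $n$.

\subsection{Paralinearization of the system}

For an operator $A$ on $\xT^2$, let $A^\flat$ be obtained by keeping only the entries $A(\xi',\xi)$ with $|\xi'-\xi|\le|\xi|/2$, and let $A^\sharp=A-A^\flat$. This crude version of the paradifferential quantization is sufficient here. It is applied at each time, and it respects the symmetries. Suppose that $|A(\xi+\theta,\xi)|\le C_A\jb{\theta}^{-j}\jb{\xi}$. Then Schur's test shows the following.
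\begin{enumerate}
\item[(P1)] If $j\ge3$, then $A^\flat\colon H^{\sigma+1}\to H^\sigma$ for \emph{every} $\sigma$, with norm at most $C_\sigma C_A$. If $j\ge4$, then $\jb{D}^\sigma A^\flat\jb{D}^{-\sigma}-A^\flat$ is bounded on $L^2$.
\item[(P2)] If $j\ge2\sigma+4$ and $\sigma\ge0$, then $A^\sharp\colon H^{-\sigma}\to H^\sigma$, with norm at most $C_\sigma C_A$.
\end{enumerate}

The next lemma is Bony's paralinearization theorem for the nonlocal map $X$. It follows from analyticity and translation invariance alone.

\begin{lemm}\label{l:para}
There is $\delta_0>0$ such that the following holds on the complex ball $\nm{U}_{\sE^6}<\delta_0$.

i) For all $\sigma$ and $0\le j\le r$, the map $U\mapsto X'(U)^\flat$ is bounded and holomorphic with values in the operators from $H^j(\xT;H^{\sigma+4})$ to $H^j(\xT;H^\sigma)$.

ii) For every $\sigma\ge6$, the remainder $\cR(U)=X(U)-X'(U)^\flat U$ is holomorphic from the intersection of this ball with $\sE^\sigma$ to $\sE^{2\sigma-10}$, and is bounded on bounded sets.
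\end{lemm}

\begin{proof}
By Theorem~\ref{t:DN}~iii), $X(U)=\sum_{m\ge1}X_m(U,\dots,U)$, with symmetric $m$-linear maps $X_m$ of norm at most $C^m$ from $H^{7/2}$ to $H^{5/2}$. They commute with translations, so
\[
X_m(U,\dots,U)=\sum_{\xi_1,\dots,\xi_m}\hat X_m(\xi_1,\dots,\xi_m)\bigl[\hat U(\xi_1),\dots,\hat U(\xi_m)\bigr]e^{i\xi\cdot x},
\]
where $\xi=\xi_1+\dots+\xi_m$ and $|\hat X_m|\le C^m\prod\jb{\xi_i}^4$. We regard the Fourier coefficients in $x$ as elements of the algebra $H^r(\xT)$, over which $H^j(\xT)$ is a module. Note that
\[
\sum_\xi\jb{\xi}^{\sigma-2}\nm{\hat U(\xi)}_{H^r(\xT)}\le C\nm{U}_{\sE^\sigma}.
\]
By Young's inequality, the term of $X'(U)^\flat$ that comes from $X_m$ has norm at most $C_\sigma mC^m\nm{U}_{\sE^6}^{m-1}$, with $C$ independent of $\sigma$. This proves i).

The term $\cR_m$ of degree $m$ in $\cR$ is obtained by multiplying $\hat X_m$ by
\[
1-\#\{\,i:\ |\xi-\xi_i|\le|\xi_i|/2\,\}.
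\]
This factor has modulus at most $m$, and it vanishes for $m=1$. For $m\ge2$, label the frequencies so that $|\xi_1|$ is the largest and $\jb{\xi_2}=\max_{i\ge2}\jb{\xi_i}$. If $|\xi_1|\ge4m\jb{\xi_2}$, then only $i=1$ is counted and the factor vanishes. Otherwise
\[
\jb{\xi}^{2\sigma-10}\le C_\sigma m^{4\sigma}\jb{\xi_1}^{\sigma-4}\jb{\xi_2}^{\sigma-6}.
\]
Young's inequality now gives
\[
\nm{\cR_m(U)}_{\sE^{2\sigma-10}}\le C_\sigma m^{4\sigma+3}C^m\nm{U}_{\sE^\sigma}^2\nm{U}_{\sE^6}^{m-2},
\]
again with $C$ independent of $\sigma$. Summing over $m$ proves ii).
\end{proof}

Let $U=\Ua+W$. Subtracting the identities $F=\partial_tU-X'(U)^\flat U-\cR(U)$ at $U$ and at $\Ua$, we obtain
\begin{equation}\label{paraeq}
F(U)=F(\Ua)+\cP W-Q,
\end{equation}
where
\begin{align*}
\cP(\eps,W)&=\partial_t-X'(U)^\flat-X'(\Ua)^\sharp,\\
Q(\eps,W)&=\bigl(X'(U)^\flat-X'(\Ua)^\flat\bigr)\Ua+\cR(U)-\cR(\Ua)-X'(\Ua)^\sharp W .
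\end{align*}
Since $\Ua$ is smooth, $X'(\Ua)^\sharp$ is infinitely smoothing in $x$, and it depends smoothly on $\eps$. We have $\cP(\eps,0)=F'(\Ua)$, so \eqref{paraeq} shows that $Q$ vanishes to second order at $W=0$. In other words, the last term of $Q$ removes the linear part of the others. By Lemma~\ref{l:para}, $Q$ is holomorphic in $(\eps,W)$, and Cauchy's estimates give
\begin{equation}\label{Q}
\nm{Q}_{\sE^{2\sigma-10}}+\nm{\partial_\eps Q}_{\sE^{2\sigma-10}}\le C_\sigma\nm{W}_{\sE^\sigma}^2,\qquad
\nm{\partial_WQ}_{\sE^\sigma\to\sE^{2\sigma-10}}\le C_\sigma\nm{W}_{\sE^\sigma},
\end{equation}
for $\sigma\ge6$, when $\eps$ and $\nm{W}_{\sE^\sigma}$ are small. For the inclusion $Q\in\sE^{2\sigma-10}$ alone, it is enough that $W$ belong to $\sE^\sigma$ and be small in $\sE^6$.

\subsection{Inversion of the paradifferential operator}

Proposition~\ref{p:inverse} concerns one pair of spaces. For $\cP$ it extends to the whole scale, with no further assumption on the regularity of $W$. Set $d=2\tau+4r$.

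\begin{prop}\label{p:P}
Let $\eps_0$ and $\gamma\le\eps_0$ be small. Suppose that $(\eps,W)$ is $\gamma$-admissible and that $\nm{W}_{\sE^{r+6}}\le\gamma^9$. Then $\cP$ is injective on $\sH_+^{-2\tau}$. For every integer $\sigma\ge0$ and every $f\in\sE_-^{\sigma+d}$, the equation $\cP Z=f$ has a solution in $\sE_+^\sigma$, and
\[
\nm{\cP^{-1}f}_{\sE^\sigma}\le C_\sigma\gamma^{-2(\sigma+4r+1)}\nm{f}_{\sE^{\sigma+d}} .
\]
The smallness conditions do not depend on $\sigma$.
\end{prop}

\begin{proof}
{\sc Step} 1: Low regularity. With $\cD=F'(U)$, we have $\cP-\cD=(X'(U)-X'(\Ua))^\sharp$. The map $U\mapsto X'(U)$ is smooth with values in $\Psi^1$. By (P2), the norm of $\cP-\cD$ from $\sH^{-2\tau}$ to $\sH^{2\tau}$ is thus $O(\gamma^9)$. Hence both parts of Proposition~\ref{p:inverse} hold for $\cP$.

\smallbreak
\noindent{\sc Step} 2: The operator $\Lambda^\flat$. Consider
\[
[\partial_t-X'(U)^\flat,\Lambda^\flat]=[\cD,\Lambda]-[\cD,\Lambda^\sharp]+[X'(U)^\sharp,\Lambda^\flat].
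\]
By Proposition~\ref{p:Lambda} and (P2), the right-hand side is bounded from $\sH^{-2\tau}$ to $\sH^0$. The entries of the left-hand side vanish unless $|\xi|/4\le|\xi'|\le4|\xi|$. By a dyadic decomposition, it therefore maps $\sH^{\sigma-2\tau}$ to $\sH^\sigma$ for every $\sigma$. The same is then true of $[\cP,\Lambda^\flat]$.

Next, $(\Lambda-\jb{D})^\flat$ has norm at most $1/4$ from $\sH^1$ to $\sH^0$. By the second part of (P1), $\Lambda^\flat+C$ is an isomorphism from $\sH^{\sigma+1}$ to $\sH^\sigma$ for all $C\ge C_\sigma$. Consequently, if $Z$ and $\Lambda^\flat Z$ belong to $\sH^\sigma$, then $Z\in\sH^{\sigma+1}$, with the corresponding estimate.

\smallbreak
\noindent{\sc Step} 3: Regularity in $x$. Let $m\ge1$ and $f\in\sH_-^{2\tau+m}$, and suppose we already know that $Z=\cP^{-1}f\in\sH^{m-1}$. Then $Z'=(\Lambda^\flat)^mZ$ belongs to $\sH_+^{-1}$ and satisfies
\[
\cP Z'=(\Lambda^\flat)^mf+[\cP,(\Lambda^\flat)^m]Z\in\sH_-^{2\tau}.
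\]
By Step 1, this equation has a solution in $\sH_+^0$ and at most one in $\sH_+^{-1}$. So $Z'\in\sH^0$, and Step 2 gives $Z\in\sH^m$, with
\[
\nm{Z}_m\le C_m\gamma^{-2}\bigl(\nm{f}_{2\tau+m}+\nm{Z}_{m-1}\bigr).
\]
By induction, $\nm{Z}_m\le C_m\gamma^{-2(m+1)}\nm{f}_{2\tau+m}$.

\smallbreak
\noindent{\sc Step} 4: Regularity in $t$. We have $\partial_tZ=f+X'(U)^\flat Z+X'(\Ua)^\sharp Z$. Using Lemma~\ref{l:para}~i) $r$ times, we obtain
\[
\nm{Z}_{\sE^\sigma}\le C_\sigma\bigl(\nm{f}_{\sE^{\sigma+4r}}+\nm{Z}_{\sigma+4r}\bigr).
\]
Step 3 with $m=\sigma+4r$ completes the proof.
\end{proof}

\subsection{Proof of Proposition~\ref{p:dyadic}}\label{s:end}

Set
\[
s=2d+14,\qquad \beta=2(s+d+4r+5)+1,\qquad N_0=8\beta(n+2),
\]
and
\[
\gamma=\eps_0^{n+2},\qquad \delta=\gamma^{4\beta}.
\]
Thus $2s-10=s+2d+4$ and $\eps_0^{N_0}=\delta^2$. Let $\mathcal{B}$ be the closed ball of radius $\delta$ in $\sE_+^s$, and let $\mathcal{G}\subset I\times\mathcal{B}$ be the set of $\gamma$-admissible pairs. It is not empty, by Corollary~\ref{c:measure}. On $\mathcal{G}$ define
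\[
\mathcal{F}(\eps,W)=\cP(\eps,W)^{-1}g(\eps,W),\qquad g(\eps,W)=Q(\eps,W)-F(\Ua).
\]
By \eqref{paraeq}, if $(\eps,W)\in\mathcal{G}$ and $W=\mathcal{F}(\eps,W)$, then $\Ua+W$ solves \eqref{WW}.

\smallbreak
\noindent{\sc Step} 1: Estimates on $\mathcal{G}$. By \eqref{residual} and \eqref{Q}, the map $g\colon I\times\mathcal{B}\to\sE_-^{s+2d+4}$ is $O(\delta^2)$ and has Lipschitz constant $O(\delta)$. By Proposition~\ref{p:P}, if $\eps_0$ is small, $\cP^{-1}$ has norm at most $\gamma^{-\beta}$ from $\sE_-^{\sigma+d}$ to $\sE_+^\sigma$ for $\sigma=s$ and for $\sigma=s+d+4$. For two points of $\mathcal{G}$, with obvious notation,
\[
\mathcal{F}_1-\mathcal{F}_2=\cP_1^{-1}(g_1-g_2)+\cP_1^{-1}(\cP_2-\cP_1)\cP_2^{-1}g_2 .
\]
By Lemma~\ref{l:para}~i), the norm of $\cP_2-\cP_1$ from $\sE^{s+d+4}$ to $\sE^{s+d}$ is at most $C$ times the distance between the two points. Hence $\mathcal{F}$ maps $\mathcal{G}$ into $\mathcal{B}$, with Lipschitz constant at most
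\[
C(\gamma^{-\beta}\delta+\gamma^{-2\beta}\delta^2)\le\gamma^{2\beta}.
\]

\smallbreak
\noindent{\sc Step} 2: The fixed point. Kirszbraun's theorem states that a Lipschitz map from a subset of a Hilbert space to a Hilbert space extends to the whole space with the same constant. We extend $\mathcal{F}$ in this way to $\xR\times\sE_+^s$, and compose the extension with the nearest point projection onto $\mathcal{B}$. For \emph{every} $\eps\in I$, the resulting contraction has a unique fixed point $W(\eps)\in\mathcal{B}$. The curve $\eps\mapsto W(\eps)$ has Lipschitz constant at most $2\gamma^{2\beta}$.

Corollary~\ref{c:measure} applies to this curve. Therefore $(\eps,W(\eps))\in\mathcal{G}$ outside a relatively open set of measure at most $C\gamma/\eps_0\le\eps_0^n$. For these values of $\eps$ the extension agrees with $\mathcal{F}$ at the fixed point, so $U=\Ua+W(\eps)$ solves \eqref{WW}. Moreover $U-\sum_{j\le n}\eps^jU_j=O(\eps^{n+1})$ in $C^n$.

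\smallbreak
\noindent{\sc Step} 3: Smoothness. Fix such an $\eps$, and suppose that $W\in\sE^\sigma$ for some integer $\sigma\ge s$. Then $g\in\sE^{2\sigma-10}$, and Proposition~\ref{p:P} gives
\[
W=\cP^{-1}g\in\sE^{2\sigma-10-d}\subset\sE^{\sigma+1}.
\]
Hence $W\in\sE^\sigma$ for all $\sigma$. The equation $\partial_tU=X(U)$ then shows that $U$ is also smooth in $t$. This proves Proposition~\ref{p:dyadic}, and with it Theorem~\ref{t:main}. \qed

\end{document}
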